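\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{open}{Open Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\dd}{\mathinner{.\,.}}

\title{Text-to-Pattern Hamming Distances in $O(nm^{0.382})$ Time for Long Texts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Text-to-Pattern Hamming Distances} problem we must count the mismatches between a pattern of length $m$ and every length-$m$ substring of a text of length $n$. From 1987 until very recently, the best algorithms spent about $\sqrt m$ time per text position. The current record is $m^{1/2-\eps_0}$ for a small unspecified constant $\eps_0>0$ [Fischer, Jin, Polak and Uzna\'nski, 2026]. We show that the exponent is far below $1/2$ once the text is longer than a sufficiently large power of the pattern length. Below, $C$ denotes a large constant.
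\begin{itemize}
\item We compute all distances exactly in deterministic time $O(nm^{0.382}+m^C)$. The algorithm extends to dominance matching and to $\ell_p$ distances for constant integers $p$. For the $k$-mismatch problem it runs in $O(nm^{\delta}(1+k/\sqrt m)^{0.764}+m^{C})$ time, for any $\delta>0$ and $C=C(\delta)$.
\item For all $n$ and $m$, we $(1+\eps)$-approximate the distances in randomized time $\OO(\eps^{-0.553}n+\eps^{-C})$. Earlier bounds were $\OO(\eps^{-0.93}n)$ [Chan, Jin, Vassilevska Williams and Xu, FOCS 2023] and $\OO(\eps^{-2/3}n)$ [Fischer, Kirkpatrick and Nakos, 2026].
\end{itemize}
Both results come from a new trade-off for multiplying a tall sparse matrix by a small dense one. Its proof is elementary. It combines an inclusion--exclusion identity on the faces of a high-dimensional grid with local decoding of Reed--Muller codes, and calls neither FFT nor fast matrix multiplication as a subroutine.
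\end{abstract}

\section{Introduction}

Let $P$ be a pattern of length $m$ and $T$ a text of length $n\ge m$. The \emph{Text-to-Pattern Hamming Distances} problem asks, for every shift $i$, in how many positions $P$ and $T[i\dd i+m-1]$ differ.

Over an alphabet of size $\sigma$, one FFT per letter solves the problem in $O(\sigma n\log m)$ time~\cite{FP74}. Abrahamson~\cite{Abr87} and Kosaraju~\cite{Kos87} used FFT only for the letters that are frequent in the pattern, and enumerated the matches of the other letters. This takes $O(n\sqrt{m\log m})$ time for any alphabet. Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} removed the logarithmic factor with a Las Vegas algorithm, and Jin and Xu~\cite{JX24} came within a $\sqrt{\log\log m}$ factor of that bound deterministically.

The first polynomial improvement came shortly after the refutation of the 3SUM and APSP hypotheses~\cite{AV26}. Fischer, Jin, Polak and Uzna\'nski~\cite{FJPU26} obtained time $O(nm^{1/2-\eps_0})$ for some constant $\eps_0>0$, using the non-rigidity of Fourier matrices. The known non-rigidity bounds save only a small power in the rank, and $\eps_0$ is correspondingly small. So $1/2$ is not the right exponent, but it could still be very close to the right one.

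\begin{open}\label{open:exact}
Can the time per text position be made substantially smaller than $\sqrt m$?
\end{open}

All the algorithms above handle a long text by cutting it into $O(n/m)$ windows of length $2m$ and solving each window separately. We show that much can be gained by solving the windows together.

\paragraph*{$(1+\eps)$-approximation.}
Karloff~\cite{Kar93} approximated all distances within a factor of $1+\eps$ in $\OO(\eps^{-2}n)$ time.\footnote{The notation $\OO$ hides factors polylogarithmic in $n$.} The exponent of $1/\eps$ was lowered to $1$ by Kopelowitz and Porat~\cite{KP15}, to $0.93$ in~\cite{CJVX23}, and to $2/3$ by Fischer, Kirkpatrick and Nakos~\cite{FKN26}. Uzna\'nski~\cite{Uzn26} then showed how to handle one window in $\OO(m+\eps^{-2})$ time. The difficult case is therefore a short pattern, $m\approx\eps^{-4/3}$, in an arbitrarily long text. There the last two algorithms only tie with the classical exact bound $n\sqrt m\approx\eps^{-2/3}n$, which~\cite{FJPU26} improves slightly. The following question was asked in~\cite{CJVX23}.

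\begin{open}\label{open:approx}
How small can the dependence on $1/\eps$ be?
\end{open}

\paragraph*{$k$-mismatch.}
In the $k$-mismatch problem, only the distances that are at most $k$ have to be reported. Gawrychowski and Uzna\'nski~\cite{GU18} solved it in $\OO(n+nk/\sqrt m)$ time, and the logarithmic factors were removed in~\cite{CGKKP20,CJVX23}. For $k$ polynomially larger than $\sqrt m$, a polynomial improvement is given in~\cite{FJPU26}, again by way of non-rigidity.

\subsection{Our results}

Throughout the paper,
\[
\gamma:=\frac{3-\sqrt5}{2}=0.38196\ldots,\qquad\text{so that}\qquad (1-\gamma)^2=\gamma .
\]
Our main theorem answers Open Question~\ref{open:exact} for long texts.

\begin{theorem}[Exact algorithm]\label{thm:exact}
For every constant $\delta\in(0,1]$ there is a constant $C=2^{O(1/\delta)}$ such that Text-to-Pattern Hamming Distances can be solved deterministically in $O(nm^{\gamma+\delta}+m^C)$ time. In particular, the problem can be solved in $O(nm^{0.382})+m^{O(1)}$ time.
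\end{theorem}

The constant $C$ is very large, and the theorem gives no improvement when $n$ is close to $m$. In that range the bound of~\cite{FJPU26} is unaffected.

For approximation, long patterns are already easy, so no assumption on $m$ is needed. This gives progress on Open Question~\ref{open:approx}.

\begin{theorem}[Approximation algorithm]\label{thm:approx}
There is a constant $C$ such that, for all $m\le n$ and $\eps\in(0,1/2]$, the $(1+\eps)$-approximate problem can be solved with high probability in $\OO(\eps^{-0.553}n+\eps^{-C})$ expected time.
\end{theorem}

The speedup carries over to the other variants considered in~\cite{CJVX23}. Table~\ref{tbl} summarizes the bounds.

\begin{theorem}[$k$-mismatch]\label{thm:kmismatch}
For every constant $\delta>0$ there is a constant $C$ such that the $k$-mismatch problem can be solved deterministically in $O\big(nm^\delta(1+k/\sqrt m)^{2\gamma}+m^C\big)$ time, where $2\gamma<0.764$.
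\end{theorem}

\begin{theorem}[Dominance and $\ell_p$ distances]\label{thm:dominance}
The counts $|\{b:P[b]\le T[i+b]\}|$ for all shifts $i$ can be computed deterministically within the time bound of Theorem~\ref{thm:exact}. For every constant integer $p\ge1$, the sums $\sum_b|T[i+b]-P[b]|^p$ can be computed within the same bound, up to a factor polylogarithmic in $n$.
\end{theorem}

\begin{table}[t]\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
problem & reference & run time\\\hline\hline
exact & Abrahamson~\cite{Abr87}, Kosaraju~\cite{Kos87} & $O(n\sqrt{m\log m})$\\
 & Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} & $O(n\sqrt m)$\\
 & Fischer, Jin, Polak and Uzna\'nski~\cite{FJPU26} & $O(nm^{1/2-\eps_0})$\\
 & new & $O(nm^{0.382}+m^C)$\\\hline
approximate & Kopelowitz and Porat~\cite{KP15} & $\OO(\eps^{-1}n)$\\
 & Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} & $\OO(\eps^{-0.93}n)$\\
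 & Fischer, Kirkpatrick and Nakos~\cite{FKN26} & $\OO(\eps^{-2/3}n)$\\
 & Uzna\'nski~\cite{Uzn26} & $\OO(n+\eps^{-2}n/m)$\\
 & new & $\OO(\eps^{-0.553}n+\eps^{-C})$\\\hline
\end{tabular}
\caption{Algorithms for Text-to-Pattern Hamming Distances.}\label{tbl}
\end{table}

All four theorems rest on the following result about matrix products. Here $\nnz(X)$ is the number of nonzero entries of $X$.

\begin{theorem}[Tall sparse times small dense]\label{thm:product}
For every constant $\delta\in(0,1]$ there is a constant $C=2^{O(1/\delta)}$ for which the following holds. Let $r\le s$, let $\theta\in[0,1]$, and let $M$ be an $s\times r$ matrix. All matrix entries are integers of absolute value $s^{O(1)}$.
\begin{enumerate}[(i)]
\item Given the nonzero entries of an $N\times s$ matrix $X$, we can compute $XM$ deterministically in time
\[
O\Big(r^\theta\big(\nnz(X)+Ns^{1-\theta}\big)\,s^\delta+s^C\Big).
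\]
\item Given an $r\times N$ matrix $Y$, after $O(Nr^\theta s^{1-\theta+\delta}+s^C)$ deterministic preprocessing time we can return any entry of $MY$ in $O(r^\theta s^\delta)$ time.
\end{enumerate}
\end{theorem}

The two endpoints of part~(i) are known. The case $\theta=1$ is the naive algorithm. The case $\theta=0$ is the theorem of Lotti and Romani~\cite{LR83} that very elongated dense products take almost linear time. Between the endpoints, the bound can be polynomially better than both.

The closest earlier result is the algorithm for selected entries of a thin matrix product presented by Alman and Vassilevska Williams~\cite{AV26}. It was simplified and extended in~\cite{KL26,Maj26,DS26}; see also~\cite{CIMY26}. In~\cite{AV26} the inner dimension is a small power of both outer dimensions. Part~(ii) needs only one outer dimension to be large. This matters here, because our main application has $s\approx r^{1.62}$.

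\subsection{Technical overview}

\paragraph{From strings to matrices.}
As in~\cite{Abr87}, we enumerate the matches of letters that occur at most $m^\gamma$ times in $P$. At most $\sigma=m^{1-\gamma}$ letters remain. Encode a text window by the indicator vector of its (position, letter) pairs. This vector has length $O(m\sigma)$ but only $O(m)$ ones, and the match counts are obtained by multiplying it with a matrix $M$ that depends only on $P$. Theorem~\ref{thm:product} does this for all windows in time about $m^\theta+\sigma^{1-\theta}$ per position. For $\theta=\gamma$, all three costs equal $m^\gamma$.

\paragraph{Weighted sums over faces.}
Parts (i) and (ii) of Theorem~\ref{thm:product} are transposes of each other, so consider part~(ii). A query asks for the inner product of a data vector, which is a column of $Y$, with a weight vector, which is a row of $M$.

Suppose first that the data is one array $Z$ on a high-dimensional grid, and that each query is an \emph{unweighted} sum over a $w$-dimensional face. Then a trade-off is easy. We store the sums over faces of dimension $(1-\theta)w$, and answer a query by adding up $r^\theta$ stored values. When the grid has enough coordinates, there are far fewer small faces than large ones.

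We obtain almost the same trade-off when every orientation of a face comes with its own arbitrary weight vector. For $w=1$ the faces are axis-parallel lines. If $\mu_h$ is the weight vector for direction $h$, then at every grid point $\xi$,
\[
\mu_h(\xi_h)\ =\ \sum_{h'}\mu_{h'}(\xi_{h'})\ -\ \sum_{h'\ne h}\mu_{h'}(\xi_{h'}).
\]
The first sum does not depend on $h$, so it can be multiplied into the data in advance. The second sum is constant along each line of direction $h$, so it can be pulled out of the query. Applying this identity $w$ times gives $2^w$ terms, and each of them can be handled in one of these two ways.

\paragraph{Superimposing many arrays.}
This is not yet a matrix product, since different orientations cut $Z$ into data vectors in different ways. So we give each orientation its own array, and encode all the arrays together, grid point by grid point, with a Reed--Muller code. Each array can be decoded from $s$ disjoint short lines of the codeword. Along the $j$-th line we use the $j$-th row of $M$ as the weight vector. Every data vector then meets every row of $M$, and the code costs only a factor of $s^\delta$.

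\paragraph{Sources of the ideas.}
Splitting the terms of a tensor-power identity into tabulated terms and terms evaluated per query is the idea of~\cite{AV26}, where it is applied to an identity of Sch\"onhage. The identity above is a form of the one underlying Strassen's laser method~\cite{Str87}. Decoding along lines goes back to Beaver and Feigenbaum~\cite{BF90}, and the use of many disjoint lines is familiar from batch codes~\cite{IKOS04}. We use it to separate subproblems that share an input. The Fourier-based separation step in the proof of $\omega\le9/4$~\cite{Ope26} has a similar purpose; the point of using a local code is that queries stay short.

\section{Preliminaries}

We write $[n]=\{0,\dots,n-1\}$ and index strings from $0$. Letters are integers of size $n^{O(1)}$. The model is the word RAM with words of logarithmic length. Hidden constants may depend on $\delta$.

A \emph{linear circuit} over a field $\F$ is a directed acyclic graph with edge weights in $\F$. Each input vertex holds a variable. Every other vertex holds the weighted sum of the values of its in-neighbors, so all values are linear forms in the inputs. The \emph{size} of the circuit is its number of vertices and edges.

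\begin{definition}
A \emph{$(B,t)$-scheme} for a family of linear forms consists of a linear circuit of size at most $B$ and, for each form in the family, an explicit expression of that form as a linear combination of at most $t$ vertex values. A scheme for a matrix $A$ is a scheme for the entries of $Az$, where $z$ is the vector of inputs.
\end{definition}

In other words, a scheme is a linear data structure with preprocessing time $O(B)$ and query time $O(t)$. By the standard transposition principle, it can also be run backwards.

\begin{lemma}\label{lem:transpose}
Given a $(B,t)$-scheme for $A$ and the nonzero entries of a row vector $x$, we can compute $xA$ with $O(t\cdot\nnz(x)+B)$ operations.
\end{lemma}
\begin{proof}
Add up the expressions for the forms $(Az)_o$ with coefficients $x_o$. This writes the form $xAz$ as a linear combination of vertex values, using $O(t\cdot\nnz(x)+B)$ operations. Now visit the non-input vertices in reverse topological order, and replace each by the weighted sum of its in-neighbors. The form does not change, and each edge is used once. At the end only input vertices remain, and their coefficients are the entries of $xA$.
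\end{proof}

We use the following known results only for Theorems~\ref{thm:approx} and~\ref{thm:kmismatch}.

\begin{lemma}\label{lem:known}
Consider a pattern of length $m$ and a text of length at most $2m$, over an alphabet of size $m^{O(1)}$.
\begin{enumerate}[(i)]
\item \emph{\cite{Kar93}} In deterministic time $m\log^{O(1)}m$ we can compute, for every shift, a number between its distance and twice its distance.
\item \emph{\cite{LV86,GG86}} After deterministic preprocessing in time $m\log^{O(1)}m$, given a shift and a number $k\ge1$, we can compute the distance at that shift or report that it exceeds $k$ in $O(k)$ time.
\item \emph{\cite[Theorem 1.1]{Uzn26}} For $1/m\le\eps\le1/2$, in expected time $(m+\eps^{-2})\log^{O(1)}m$ we can compute estimates that, with probability at least $1-m^{-10}$, all lie between the distance and $1+\eps$ times the distance.
\end{enumerate}
\end{lemma}

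\section{Multiplying a Tall Sparse Matrix by a Small Dense Matrix}

In this section we prove Theorem~\ref{thm:product}. We first build a scheme for weighted sums over faces of a grid. We then turn it into a scheme for many copies of an arbitrary matrix, and finally choose the parameters.

\subsection{Weighted Sums over Faces}

Fix integers $2\le q\le\Lambda$, $w\ge1$ and $0\le e\le w$. Our grid is
\[
\Omega:=[q]^{[w]\times[\Lambda]}.
\]
A point $\xi\in\Omega$ is thus a $w\times\Lambda$ table with entries $\xi_{i,a}\in[q]$.

Let $R\subseteq[w]$ and $g\in[\Lambda]^R$. An \emph{$(R,g)$-face} is a set of $q^{|R|}$ points in which the coordinates $(i,g_i)$ for $i\in R$ vary freely and all other coordinates are fixed. An \emph{$R$-face} is an $(R,g)$-face for some $g$; since $q\ge2$, the face determines $g$. We use two immediate facts.
\begin{enumerate}[(F1)]
\item For each $g$, the $(R,g)$-faces partition $\Omega$. So the number of $R$-faces is $|\Omega|(\Lambda/q)^{|R|}$.
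\item If $R'\subseteq R$, then every $(R,g)$-face is a disjoint union of $q^{|R|-|R'|}$ many $(R',g|_{R'})$-faces.
\end{enumerate}

A \emph{label} is a vector $h\in[\Lambda]^w$, and an \emph{$h$-cube} is a $([w],h)$-face. The projection
\[
\pi_h(\xi):=(\xi_{i,h_i})_{i\in[w]}
\]
maps every $h$-cube bijectively onto $[q]^w$.

\begin{lemma}\label{lem:faces}
Suppose that for each label $h$ we are given an arbitrary function $\mu_h\colon[q]^w\to\F$. For each label $h$ and each $h$-cube $K$, consider the linear form
\[
Q_{h,K}(Z):=\sum_{\xi\in K}\mu_h(\pi_h(\xi))\,Z(\xi)
\]
in the variables $Z(\xi)$, $\xi\in\Omega$. These forms have a $(B,t)$-scheme with
\[
B=O\big(2^w\,wq\,|\Omega|(\Lambda/q)^{w-e}\big)\qquad\text{and}\qquad t=2^wq^e .
\]
It can be constructed with $(\Lambda^w|\Omega|)^{O(1)}$ operations.
\end{lemma}

\begin{proof}
For $R\subseteq[w]$ and $g\in[\Lambda]^R$, define
\[
G_{R,g}(\xi):=\sum_{\substack{h'\in[\Lambda]^w:\\ h'_i\ne g_i\text{ for all }i\in R}}\mu_{h'}(\pi_{h'}(\xi)).
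\]
No term of this sum reads a coordinate $(i,g_i)$ with $i\in R$. Hence $G_{R,g}$ is constant on every $(R,g)$-face.

Moreover, for every label $h$ and every point $\xi$,
\begin{equation}\label{eq:ie}
\mu_h(\pi_h(\xi))=\sum_{R\subseteq[w]}(-1)^{|R|}\,G_{R,h|_R}(\xi).
\end{equation}
Indeed, the coefficient of $\mu_{h'}(\pi_{h'}(\xi))$ on the right is the sum of $(-1)^{|R|}$ over all subsets $R$ of $\{i:h'_i\ne h_i\}$. This is $1$ if $h'=h$, and $0$ otherwise.

By~\eqref{eq:ie}, it suffices to give, for each fixed $R$, a scheme with circuit size $O(wq|\Omega|(\Lambda/q)^{w-e})$ and $q^e$ terms per form for the forms
\begin{equation}\label{eq:termR}
\sum_{\xi\in K}G_{R,h|_R}(\xi)\,Z(\xi).
\end{equation}

Choose a set $J\subseteq[w]$ of size $w-e$ that is comparable with $R$. That is, $R\subseteq J$ if $|R|\le w-e$, and $J\subsetneq R$ otherwise. Choose also a chain
\[
\emptyset=J_0\subset J_1\subset\dots\subset J_{w-e}=J,\qquad |J_i|=i,
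\]
which passes through $R$ in the case $R\subseteq J$. Level $i$ of the circuit has one vertex for each $J_i$-face, and level $0$ consists of the inputs. A vertex on level $i\ge1$ adds up the values of the $q$ faces on level $i-1$ that partition its face according to (F2). We distinguish two cases.

\begin{itemize}
\item \textbf{Small-$R$ case ($R\subseteq J$).}
Directly after the level with $J_i=R$, insert an extra level that multiplies the value of each $(R,g)$-face by the constant value of $G_{R,g}$ on that face. The later levels use these scaled values. The final vertex of a $(J,g)$-face $D$ then holds
\[
\sum_{\xi\in D}G_{R,g|_R}(\xi)\,Z(\xi).
\]
An $h$-cube $K$ is a disjoint union of $q^e$ many $(J,h|_J)$-faces, and~\eqref{eq:termR} is the sum of their final values.

\item \textbf{Large-$R$ case ($J\subsetneq R$).}
We insert nothing, so the vertex of a $J$-face $D$ holds $\sum_{\xi\in D}Z(\xi)$. Again partition $K$ into $q^e$ many $(J,h|_J)$-faces. Each of them lies inside an $(R,h|_R)$-face, so $G_{R,h|_R}$ is constant on it. Thus~\eqref{eq:termR} is a linear combination of their values, with these constants as coefficients.
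\end{itemize}

There are at most $w+2$ levels, and each vertex has at most $q$ incoming edges. By (F1) and $\Lambda\ge q$, each level has at most $|\Omega|(\Lambda/q)^{w-e}$ vertices. This proves the size bound. All coefficients can be computed directly from their definitions within the stated number of operations.
\end{proof}

\subsection{Many Copies of an Arbitrary Matrix}

Next we apply Lemma~\ref{lem:faces} at every position of a Reed--Muller codeword. Below, $I_{N_0}\otimes M$ is the block-diagonal matrix with $N_0$ copies of $M$.

\begin{lemma}\label{lem:copies}
Let $r=q^w$, $s=\Lambda^w$ and $N_0=s|\Omega|/r$. Let $d\ge1$ be an integer, and let $p$ be a prime with $p^d\ge s$ and $p\ge(2d+2)^{d+1}$. For every $M\in\F_p^{s\times r}$, the matrix $I_{N_0}\otimes M$ has a $(B,t)$-scheme over $\F_p$ with
\[
B=O\Big(N_0\cdot\frac{p^{d+2}}{s}\cdot d\,2^wwq\cdot q^e\Lambda^{w-e}\Big)\qquad\text{and}\qquad t=p\,2^wq^e .
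\]
It can be constructed in $(p^{d}|\Omega|)^{O(1)}$ time.
\end{lemma}

\begin{proof}
Index the columns of $M$ by $[q]^w$. There are $s$ labels and $|\Omega|/r$ cubes per label. So we may index the $N_0$ copies by the pairs $(h,K)$, where $K$ is an $h$-cube.

Let $z_{h,K}$ be the vector of $r$ variables of the copy $(h,K)$. The $h$-cubes partition $\Omega$, so the variables with label $h$ form exactly one array on $\Omega$:
\[
Z_h(\xi):=z_{h,K}[\pi_h(\xi)],\qquad\text{where $K$ is the $h$-cube containing $\xi$.}
\]
The forms that we have to express are
\begin{equation}\label{eq:goal}
(Mz_{h,K})[j]=\sum_{\xi\in K}M[j,\pi_h(\xi)]\,Z_h(\xi),\qquad j\in[s].
\end{equation}

\paragraph{Step 1: encode.}
Let $b:=\lfloor(p-2)/(d+1)\rfloor+1$. Then $b\ge(p-1)/(d+1)\ge p/(2d+2)$, and so
\[
b^{d+1}\ge\frac{p^{d+1}}{(2d+2)^{d+1}}\ge p^d\ge s.
\]
We can therefore assign distinct points $a_h\in[b]^{d+1}\subseteq\F_p^{d+1}$ to the labels.

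For each $\xi\in\Omega$, let $f_\xi$ be the polynomial in $d+1$ variables, of degree less than $b$ in each, that takes the value $Z_h(\xi)$ at $a_h$ for every $h$ and vanishes on the rest of $[b]^{d+1}$. Its values are linear forms in the inputs. Its total degree is at most $(d+1)(b-1)\le p-2$.

The first part of the circuit computes $f_\xi(u)$ for all $\xi\in\Omega$ and all $u\in\F_p^{d+1}$. It extends the domain from $[b]$ to $\F_p$ one variable at a time, by univariate interpolation. For each $\xi$ this takes $d+1$ rounds. Each round computes at most $p^{d+1}$ values, and each value is a linear combination of $b$ earlier ones. So this part has size $O(dp^{d+2}|\Omega|)$.

\paragraph{Step 2: assign a line to each row of $M$.}
Since $p^d\ge s$, we can choose distinct vectors $v_j\in\{1\}\times\F_p^d$ for $j\in[s]$. Define the punctured lines
\[
L_{h,j}:=\{a_h+\tau v_j:\ \tau\in\F_p\setminus\{0\}\}.
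\]
For a fixed $h$, these $s$ sets are disjoint. Indeed, if $\tau v_j=\tau'v_{j'}$ with $\tau,\tau'\ne0$, then the first coordinate gives $\tau=\tau'$, and hence $j=j'$.

The polynomial $\tau\mapsto f_\xi(a_h+\tau v_j)$ has degree at most $p-2$, so its values on $\F_p$ sum to zero. Its value at $\tau=0$ is $Z_h(\xi)$. Therefore
\begin{equation}\label{eq:decode}
Z_h(\xi)=-\sum_{u\in L_{h,j}}f_\xi(u)\qquad\text{for all $h$, $j$ and $\xi$.}
\end{equation}

\paragraph{Step 3: sum over faces.}
For each $u\in\F_p^{d+1}$ and each label $h$, define $\mu^u_h\colon[q]^w\to\F_p$ by
\[
\mu^u_h(c):=\begin{cases}M[j,c]&\text{if $u\in L_{h,j}$,}\\ 0&\text{if $u\notin\bigcup_jL_{h,j}$.}\end{cases}
\]
This is well defined because the lines are disjoint. For each $u$, attach to the circuit the scheme of Lemma~\ref{lem:faces} for the functions $(\mu_h^u)_h$, with the vertices $Z^u(\xi):=f_\xi(u)$ as its inputs. Denote its forms by $Q^u_{h,K}$. Substituting~\eqref{eq:decode} into~\eqref{eq:goal} gives
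\[
(Mz_{h,K})[j]=-\sum_{u\in L_{h,j}}\ \sum_{\xi\in K}\mu^u_h(\pi_h(\xi))\,f_\xi(u)=-\sum_{u\in L_{h,j}}Q^u_{h,K}(Z^u).
\]

\paragraph{Analysis.}
The last expression is a linear combination of at most $(p-1)2^wq^e$ vertex values. Since $\Lambda\ge q$, the circuit has size
\[
O\big(dp^{d+2}|\Omega|+p^{d+1}2^wwq|\Omega|(\Lambda/q)^{w-e}\big)
=O\big(dp^{d+2}\,2^wwq\,|\Omega|(\Lambda/q)^{w-e}\big).
\]
Substituting $|\Omega|=N_0q^w/s$ gives the claimed bound on $B$. Every step is explicit and takes time polynomial in $p^d|\Omega|$.
\end{proof}

\subsection{Choosing the Parameters}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We may assume that $s$ exceeds any fixed constant, since otherwise the naive algorithms suffice. Set
\[
d:=\lceil7/\delta\rceil,\quad w:=\lceil(\log_2s)/d\rceil,\quad e:=\lfloor\theta w\rfloor,\quad q:=\max\{2,\lceil r^{1/w}\rceil\},\quad\Lambda:=\lceil s^{1/w}\rceil .
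\]
Since $1<s^{1/w}\le2^d$, we have
\[
2\le q\le\Lambda\le2^d,\qquad q\le2r^{1/w},\qquad\Lambda\le2s^{1/w},\qquad2^w\le2s^{1/d}.
\]
Pad $M$ with zeros to $s':=\Lambda^w$ rows and $q^w$ columns, and pad $X$ and $Y$ accordingly. Note that $s\le s'\le2^ws\le s^2$.

The entries of $XM$ and $MY$ have absolute value $s^{O(1)}$. By the Chinese remainder theorem, it suffices to compute them modulo a constant number of primes $p\in[s'^{1/d},2s'^{1/d}]$. For large $s$ this interval contains enough primes, and they all satisfy the hypotheses of Lemma~\ref{lem:copies} with $s'$ in place of $s$.

Fix one such prime and construct the scheme of Lemma~\ref{lem:copies}. Its number of copies is
\[
N_0=\Lambda^wq^{w(\Lambda-1)}\le s'^{\,\Lambda}\le s^{2^{d+1}},
\]
and $|\Omega|\le N_0$. So the construction takes $s^{2^{O(1/\delta)}}$ time.

We now bound $t$ and $B$. We have $p=O(s^{2/d})$ and $p^{d+2}/s'=O(p^2)$. Since $\theta-1/w<e/w\le\theta$ and $s^{1/w}=O(1)$, we also have
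\[
q^e\le2^wr^\theta,\qquad q^e\Lambda^{w-e}\le2^wr^{e/w}s^{1-e/w}=O(2^wr^\theta s^{1-\theta}).
\]
As $d$ and $q$ are bounded by constants, it follows that
\begin{align*}
t&\le p\,4^wr^\theta=O(s^{4/d}r^\theta)=O(r^\theta s^\delta),\\
B/N_0&=O(p^2\,4^w\,w\,r^\theta s^{1-\theta})=O(s^{6/d}\log s\cdot r^\theta s^{1-\theta})=O(r^\theta s^{1-\theta+\delta}).
\end{align*}

For part~(i), divide the rows of $X$ into $\lceil N/N_0\rceil$ groups of $N_0$ rows, filling up the last group with zero rows. Concatenate the rows of a group into one vector $x$. Then $x(I_{N_0}\otimes M)$ consists of the corresponding rows of $XM$. By Lemma~\ref{lem:transpose}, all groups together take $O(t\cdot\nnz(X)+(N/N_0+1)B)$ time. Since $B=s^{2^{O(1/\delta)}}$, this is within the claimed bound.

For part~(ii), group the columns of $Y$ in the same way. Evaluate the circuit on each group and store all vertex values. Each entry of $MY$ is then a known linear combination of $t$ stored values.
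\end{proof}

\section{Exact Text-to-Pattern Hamming Distances}

\subsection{Batched Sums of Sparse Correlations}

We first restate Theorem~\ref{thm:product} in a form suited to strings. All vectors are extended by zeros to all of $\Z$.

\begin{lemma}\label{lem:corr}
For every constant $\delta\in(0,1]$ there is a constant $C=2^{O(1/\delta)}$ for which the following holds. Let $1\le\sigma=O(m)$ and $\theta\in[0,1]$. We are given vectors $y_c$ and $x^{(v)}_c$ for $c\in[\sigma]$ and $v\in[N]$. They are supported on $[3m]$ and have integer entries of absolute value $m^{O(1)}$. The vectors $x^{(v)}_c$ are given as lists, with $z$ nonzero entries in total. Then the values
\[
\sum_{c\in[\sigma]}\ \sum_bx^{(v)}_c[i+b]\,y_c[b]\qquad(v\in[N],\ -3m\le i<3m)
\]
can be computed deterministically in $O\big((zm^\theta+Nm\sigma^{1-\theta})m^\delta+m^C\big)$ time.
\end{lemma}
\begin{proof}
For $c\in[\sigma]$ and $a\in[6m]$, define $X[v,(c,a)]:=x_c^{(v)}[a]$ and $M[(c,a),i]:=y_c[a-i]$. The desired values are the entries of $XM$. Apply Theorem~\ref{thm:product}(i) with $r=6m$, $s=6m\sigma=O(m^2)$, and $\delta/2$ in place of $\delta$.
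\end{proof}

From now on, the $v$-th \emph{window} is $T[vm\dd vm+2m-1]$, cut off at the end of $T$ if necessary. It is responsible for the valid shifts among $vm,\dots,vm+m-1$. There are $N=\lfloor n/m\rfloor$ windows.

\subsection{Text-to-Pattern Hamming Distances}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
It suffices to count the matches at every shift. Sort the pattern and look up each text letter in it by binary search. This takes $O(n\log m)$ time. Call a letter \emph{heavy} if it occurs more than $m^\gamma$ times in $P$, and \emph{light} otherwise.

For each text position $a$ with a light letter, and each $b$ with $P[b]=T[a]$, we add one to the counter of the shift $a-b$ if that shift is valid. This takes $O(nm^\gamma)$ time.

There are $\sigma\le m^{1-\gamma}$ heavy letters, and we are done if there are none. For a heavy letter $c$, let $y_c$ be the indicator vector of $c$ in $P$, and let $x_c^{(v)}$ be the indicator vector of $c$ in the $v$-th window. The latter vectors have $z\le2n$ nonzero entries in total. Lemma~\ref{lem:corr} with $\theta=\gamma$ counts the matches of heavy letters at all shifts in time
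\[
O\big((nm^\gamma+nm^{(1-\gamma)^2})m^\delta+m^C\big)=O(nm^{\gamma+\delta}+m^C).\qedhere
\]
\end{proof}

\begin{remark}
The proof makes no use of the Toeplitz structure of $M$, so it also applies to the equality product of an $N\times m$ matrix $A$ and an $m\times m$ matrix $A'$. Call a pair $(j,c)$ heavy if the value $c$ occurs more than $m^\gamma$ times in row $j$ of $A'$. There are at most $m^{2-\gamma}$ heavy pairs. Enumerating the other matches, and applying Theorem~\ref{thm:product}(i) with $r=m$, $s=\lceil m^{2-\gamma}\rceil$ and $\theta=\gamma$, gives time $O(Nm^{1.382})+m^{O(1)}$. The classical method~\cite{Mat91} takes about $Nm^{1.5}$ time for this shape, even with linear-time dense matrix multiplication.
\end{remark}

\subsection{\texorpdfstring{$k$}{k}-Mismatch}

The reduction below follows~\cite{CFPSS16,GU18,CGKKP20}. We spell it out because we need the vectors on the pattern side to be the same for all windows.

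\begin{proof}[Proof of Theorem~\ref{thm:kmismatch}]
By increasing $k$ if necessary, we may assume that $\sqrt m\le k\le m$. Rename the pattern letters as numbers in $[m]$, and map all other letters to $m$. Run Lemma~\ref{lem:known}(i) on every window, and call a shift a \emph{candidate} if its estimate is at most $2k$. Every shift with distance at most $k$ is a candidate, and every candidate has distance at most $2k$.

Call $\rho\in\{1,\dots,k\}$ a \emph{near-period} if $P[b]\ne P[b+\rho]$ for at most $4k$ indices $b\in[m-\rho]$. We can find one, if it exists, in $O(m^2)$ time. If two candidates differ by $\rho\le k$, then $\rho$ is a near-period by the triangle inequality. So if there is no near-period, each window has $O(m/k)$ candidates, and Lemma~\ref{lem:known}(ii) finishes the job in $n\log^{O(1)}m$ total time.

Otherwise, fix a near-period $\rho$. Consider a window that has a candidate. Let $i_1$ and $i_2$ be its first and last candidate, and let $T':=T[i_1\dd i_2+m-1]$. The alignments of $P$ at $i_1$ and $i_2$ together cover $T'$. Each of these two alignments contains at most $2k+4k+2k=8k$ pairs $(a,a+\rho)$ with $T'[a]\ne T'[a+\rho]$. At most $\rho\le k$ pairs of positions of $T'$ at distance $\rho$ lie inside neither alignment.

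Let $x_c$ and $y_c$ be the indicator vectors of the letter $c$ in $T'$ and in $P$, and put
\[
x'_c[a]:=x_c[a]-x_c[a-\rho],\qquad y'_c[b]:=y_c[b]-y_c[b-\rho].
\]
These vectors are supported on $[3m]$. By the previous paragraph they have $O(k)$ nonzero entries in total, including the $O(\rho)$ entries at the ends of the strings. The vectors $y'_c$ do not depend on the window.

The number of matches at shift $i$ of $T'$ is $f(i):=\sum_{c,b}x_c[i+b]y_c[b]$. Expanding the differences gives
\[
f'(i):=\sum_{c,b}x'_c[i+b]\,y'_c[b]=2f(i)-f(i-\rho)-f(i+\rho).
\]
Since $f(i)=0$ for $i\le-m$, this recurrence recovers $f(i)$ for all $i<m$ from $f'$ in $O(m)$ time.

It remains to compute $f'$ for all windows. Write $k=m^{1/2+\eta}$ with $0\le\eta\le1/2$, and set
\[
\sigma:=m^{2(1-\gamma)\eta}\le k,\qquad\theta:=\tfrac12-(1-2\gamma)\eta\in[\gamma,\tfrac12].
\]
Call $c$ heavy if $y'_c$ has more than $k/\sigma$ nonzero entries. The other letters cost $O(k^2/\sigma)$ time per window by enumeration. There are $O(\sigma)$ heavy letters. For them, one call to Lemma~\ref{lem:corr} costs $O((km^\theta+m\sigma^{1-\theta})m^\delta)$ per window, plus $O(m^C)$ overall. Finally,
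\[
k^2/\sigma=km^\theta=m^{1+2\gamma\eta},\qquad m\sigma^{1-\theta}\le m^{1+2(1-\gamma)^2\eta}=m^{1+2\gamma\eta},
\]
and $m^{2\gamma\eta}=(k/\sqrt m)^{2\gamma}$. Summing over the at most $n/m$ windows proves the theorem.
\end{proof}

\subsection{Dominance Matching and \texorpdfstring{$\ell_p$}{lp} Distances}

\begin{proof}[Proof of Theorem~\ref{thm:dominance}]
We solve a slightly more general problem. Given weights $\alpha\in\{0,1\}^n$ and $\beta\in\{0,1\}^m$, we compute for all shifts $i$ the sum
\begin{equation}\label{eq:dom}
\sum_{b:\,P[b]\le T[i+b]}\alpha[i+b]\,\beta[b].
\end{equation}

Sort the pattern positions by their letters, and let $g:=\lceil m^\gamma\rceil$. For a text position $a$, the set $\{b:P[b]\le T[a]\}$ is a prefix of this order, which we find by binary search. Write its length as $c(a)g+g'$ with $0\le g'<g$. The last $g'$ positions of the prefix are handled one at a time, in $O(nm^\gamma)$ total time.

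For the rest, let $y_c$ agree with $\beta$ on the first $cg$ positions of the order and vanish elsewhere. Let $x_c[a]:=\alpha[a]$ if $c(a)=c$, and $x_c[a]:=0$ otherwise. The remaining part of~\eqref{eq:dom} equals $\sum_{c,b}x_c[i+b]y_c[b]$. There are $O(m^{1-\gamma})$ values of $c$, and the restrictions of the $x_c$ to the windows have at most $2n$ nonzero entries. So Lemma~\ref{lem:corr} with $\theta=\gamma$ takes $O(nm^{\gamma+\delta}+m^C)$ time.

For $\ell_p$ distances, write $\mathbf 1_{y\le x}$ for the indicator of $y\le x$, and use
\[
|x-y|^p=(y-x)^p+\mathbf 1_{y\le x}\cdot\big((x-y)^p-(y-x)^p\big).
\]
After expansion into monomials, the first term gives $O(1)$ ordinary convolutions. The second gives $O(1)$ sums of the form~\eqref{eq:dom} with $O(\log n)$-bit weights. Splitting these weights by sign and into bits leaves $O(\log^2n)$ instances with weights in $\{0,1\}$.
\end{proof}

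\section{Approximate Text-to-Pattern Hamming Distances}

We use the exact algorithm for short patterns and Uzna\'nski's algorithm for long ones.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $m_0:=\eps^{-2/1.382}$. Then
\[
m_0^{0.382}=\eps^{-2}/m_0=\eps^{-0.764/1.382}\le\eps^{-0.553}.
\]
If $m\le m_0$, then Theorem~\ref{thm:exact} computes the exact distances in $O(\eps^{-0.553}n)+\eps^{-O(1)}$ time.

If $m>m_0$, then $\eps>1/m$. Rename the letters as in the proof of Theorem~\ref{thm:kmismatch}. On every window, run Lemma~\ref{lem:known}(iii) independently $\Theta(\log n)$ times and take the median at each shift. By a Chernoff bound and a union bound over the windows, all medians are $(1+\eps)$-approximations with high probability. The expected time is
\[
\OO\big((n/m)(m+\eps^{-2})\big)\le\OO(n+n\eps^{-2}/m_0)\le\OO(\eps^{-0.553}n).\qedhere
\]
\end{proof}

\section{Open Problems}

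\begin{itemize}
\item Can the exponent $0.382$, or any exponent well below $1/2$, be achieved for $n=O(m)$? Even reducing the constant $C$ in Theorem~\ref{thm:exact} to $(1/\delta)^{O(1)}$ would be interesting.
\item Our algorithm exploits the sparsity of $X$ but not that of $M$. Suppose that the cost per nonzero entry of $X$ in Theorem~\ref{thm:product} could be lowered from $r^\theta$ to $\kappa^\theta$ when each row of $M$ has at most $\kappa$ nonzero entries. Then grouping the letters by frequency would give the exponent $1/4$ for long texts. Is this possible?
\item Can Text-to-Pattern Hamming Distances be solved in $O(nm^\delta+m^{C(\delta)})$ time for every $\delta>0$?
\end{itemize}

\begin{thebibliography}{CGKKP20}\small

\bibitem[Abr87]{Abr87} K. Abrahamson. Generalized string matching. \emph{SIAM J. Comput.} 16(6):1039--1051, 1987.

\bibitem[AV26]{AV26} J. Alman and V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

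\bibitem[BF90]{BF90} D. Beaver and J. Feigenbaum. Hiding instances in multioracle queries. In \emph{STACS}, 1990.

\bibitem[CFPSS16]{CFPSS16} R. Clifford, A. Fontaine, E. Porat, B. Sach and T. Starikovskaya. The $k$-mismatch problem revisited. In \emph{SODA}, 2016.

\bibitem[CGKKP20]{CGKKP20} T. M. Chan, S. Golan, T. Kociumaka, T. Kopelowitz and E. Porat. Approximating text-to-pattern Hamming distances. In \emph{STOC}, 2020.

\bibitem[CIMY26]{CIMY26} T. M. Chan, R. Itakura, Z. Ma and Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

\bibitem[CJVX23]{CJVX23} T. M. Chan, C. Jin, V. Vassilevska Williams and Y. Xu. Faster algorithms for text-to-pattern Hamming distances. In \emph{FOCS}, 2023. arXiv:2310.13174.

\bibitem[FJPU26]{FJPU26} N. Fischer, C. Jin, A. Polak and P. Uzna\'nski. Text-to-pattern Hamming distances in time $O(n^{3/2-\epsilon})$. arXiv:2612.33667, 2026.

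\bibitem[FKN26]{FKN26} N. Fischer, Y. Kirkpatrick and V. Nakos. Faster approximate text-to-pattern Hamming distances via near-optimal sumset estimation. arXiv:2611.05725, 2026.

\bibitem[FP74]{FP74} M. J. Fischer and M. S. Paterson. String-matching and other products. In \emph{Complexity of Computation}, SIAM--AMS Proceedings 7, 1974.

\bibitem[GG86]{GG86} Z. Galil and R. Giancarlo. Improved string matching with $k$ mismatches. \emph{SIGACT News} 17(4):52--54, 1986.

\bibitem[GU18]{GU18} P. Gawrychowski and P. Uzna\'nski. Towards unified approximate pattern matching for Hamming and $L_1$ distance. In \emph{ICALP}, 2018.

\bibitem[IKOS04]{IKOS04} Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai. Batch codes and their applications. In \emph{STOC}, 2004.

\bibitem[JX24]{JX24} C. Jin and Y. Xu. Shaving logs via large sieve inequality: Faster algorithms for sparse convolution and more. In \emph{STOC}, 2024.

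\bibitem[Kar93]{Kar93} H. Karloff. Fast algorithms for approximately counting mismatches. \emph{Inf. Process. Lett.} 48(2):53--60, 1993.

\bibitem[KL26]{KL26} S. R. Karingula and S. Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

\bibitem[Kos87]{Kos87} S. R. Kosaraju. Efficient string matching. Manuscript, 1987.

\bibitem[KP15]{KP15} T. Kopelowitz and E. Porat. Breaking the variance: Approximating the Hamming distance in $1/\epsilon$ time per alignment. In \emph{FOCS}, 2015.

\bibitem[LR83]{LR83} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theor. Comput. Sci.} 23:171--185, 1983.

\bibitem[LV86]{LV86} G. M. Landau and U. Vishkin. Efficient string matching with $k$ mismatches. \emph{Theor. Comput. Sci.} 43:239--249, 1986.

\bibitem[Maj26]{Maj26} R. Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.

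\bibitem[Mat91]{Mat91} J. Matou\v{s}ek. Computing dominances in $E^n$. \emph{Inf. Process. Lett.} 38(5):277--278, 1991.

\bibitem[Ope26]{Ope26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

\bibitem[Str87]{Str87} V. Strassen. Relative bilinear complexity and matrix multiplication. \emph{J. Reine Angew. Math.} 375/376:406--443, 1987.

\bibitem[Sub26]{DS26} Subquadratic time matrix multiplication data structures beyond the dual exponent, with applications. Preprint, arXiv:2612.46974.

\bibitem[Uzn26]{Uzn26} P. Uzna\'nski. Approximating text-to-pattern Hamming distances via sparse colored convolution. arXiv:2612.08411, 2026.

\end{thebibliography}

\end{document}
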